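\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{constr}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Tr}{\mathrm{Tr}}
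\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Res}{\mathrm{R}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\tame}{\mathrm{t}}
\DeclareMathOperator{\cores}{cores}
\DeclareMathOperator{\res}{res}

\title{Zero-cycles on linear algebraic groups over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\tableofcontents

\begin{abstract}
We prove that the Chow group of zero-cycles of degree zero on a smooth compactification of a connected linear algebraic group $G$ over a $p$-adic field $K$ is finite. Colliot-Thélène had shown this for the prime-to-$p$ part. We identify the $p$-primary part with that of the group $G(K)/R$ of $R$-equivalence classes, with no hypothesis on $p$, on the dimension or on the ramification. The proof uses no integral model. It rests on a Brauer class on a Kummer curve, which produces rational equivalences between rational points and wildly ramified closed points.
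\end{abstract}

\section*{Introduction}

Let $X$ be a smooth projective variety over a $p$-adic field $K$ and let $A_0(X)$ be its Chow group of zero-cycles of degree zero. A conjecture of Colliot-Thélène \cite{CT95} predicts that the Albanese kernel of $X$ is the sum of a finite group and a divisible group. When $X$ is geometrically rationally connected, $A_0(X)$ has finite exponent and the conjecture says that it is finite. This is known for geometrically rational surfaces \cite{CT83}, and the group vanishes when $X$ has smooth and separably rationally connected reduction \cite{Kol04}. In higher dimension and with bad reduction, a basic test case is that of compactifications of linear algebraic groups.

\begin{theorem*}(\cite{CT05})
Let $X$ be a smooth compactification of a connected linear algebraic group over a $p$-adic field. Then the prime-to-$p$ part of the torsion group $A_0(X)$ is finite.
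\end{theorem*}

The $p$-primary part was left open in \textit{loc.\ cit.}, even for tori. The finiteness theorem of Saito and Sato \cite{SS10} applies to many more varieties, but it too concerns the prime-to-$p$ part only. For tori of small dimension, Merkurjev computed the whole group by means of $K$-theory, in terms of Manin's $R$-equivalence.

\begin{theorem*}(\cite{Mer08})
Let $X$ be a smooth compactification of a torus $T$ of dimension at most $3$ over a field $k$. Then $x\mapsto [x]-[1]$ is an isomorphism $T(k)/R\to A_0(X)$.
\end{theorem*}

The difficulty at $p$ comes from wild ramification. For a connected linear group $G$, each finite extension $E/K$ contributes only finitely many classes to $A_0(X)$, because $G(E)/R$ is finite. The problem is to compare the contributions of different fields. To study the $\ell$-primary part, one may enlarge $K$ by extensions of degree prime to $\ell$. If $\ell\neq p$, the number of extensions of degree $\ell$ stays bounded in this process. If $\ell=p$, it does not, and infinitely many fields have to be related by rational equivalences.

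In this paper we construct these rational equivalences and settle the remaining case. We first show that a rational point of a torus can be moved to a closed point whose residue field is a sufficiently general Kummer extension of degree $p$. We then deduce a norm principle for arbitrary extensions, and we finally pass from tori to all connected linear groups. The conjecture for general rationally connected varieties is not addressed.

Here is an outline of the four sections.

\subsection*{$R$-equivalence on linear algebraic groups}

As in \cite{CT05}, our starting point is the description of $G(K)/R$ by a flasque resolution. We recall it, together with the fact that norm maps are bijective on $R$-equivalence classes of a torus for extensions which are linearly disjoint from its splitting field (Lemma~\ref{cores}).

\subsection*{A Brauer class on a Kummer curve}

Let $T$ be a torus split by a Galois extension $F/K$. By the theorem of Tate and Nakayama, the points of $T(K)$ are, up to norms from $F$, cup products with the fundamental class in $\Br(F/K)$. A curve $C$ with a Brauer class split by $F$ therefore comes with many rational maps to $T$. We find such a class on the curve
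\[y^p=s^{pN}+a\]
when $N$ is a large power of $p$. By Lichtenbaum's duality theorem \cite{Lic69}, the splitting can be tested at closed points. The only points which need an argument have degree prime to $p$ over $F$, hence are tamely ramified. This gives the following result.

\begin{theorem*}(Corollary~\ref{goingup})
Assume that $K$ contains the $p$-th roots of unity and that $[F:K]$ is a power of $p$. Let $a\in K^\times$ have valuation prime to $p$, and assume that $a$ is not a $p$-th power in the maximal tame extension of $F$. Then, for any $x\in T(K)$, the cycle $[x]+(p-1)[1]$ on a smooth compactification of $T$ is rationally equivalent to the cycle of a $K(a^{1/p})$-point of $T$.
\end{theorem*}

\subsection*{The norm principle for tori}

Write $\varphi(x)$ for the $p$-primary component of $[x]-[1]$, and $\Tr_{E/K}$ for the pushforward of zero-cycles.

\begin{theorem*}(Theorem~\ref{normtori})
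Let $T$ be a torus over $K$, let $E$ be a finite étale $K$-algebra and let $x\in T(E)$. Then $\Tr_{E/K}\varphi(x)=\varphi(\Nm_{E/K}x)$.
\end{theorem*}

For split algebras, this says that $\varphi$ is additive. We prove it by a device which is familiar from the study of Somekawa $K$-groups \cite{Kah92,RS00}: a product vanishes if one factor is a trace from a field over which the other factor vanishes. For cyclic extensions of degree $p$, we apply the Weil transfer of cycles (see \cite{Kar00}) to the curve above.

\subsection*{Zero-cycles on linear algebraic groups}

The norm principle passes to quasi-split groups through a maximal torus, and to all groups by going up to a field over which they are quasi-split. We obtain our main result.

\begin{mainthm}(Theorem~\ref{main})
Let $X$ be a smooth compactification of a connected linear algebraic group $G$ over a $p$-adic field $K$. Then $\varphi$ induces an isomorphism of $p$-primary parts
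\[(G(K)/R)\{p\}\xrightarrow{\sim}A_0(X)\{p\}.\]
In particular, the group $A_0(X)$ is finite.
\end{mainthm}

It follows that the Brauer--Manin pairing detects all of $A_0(X)\{p\}$, and that Merkurjev's isomorphism holds in every dimension for tori over $K$ split by an extension of $p$-power degree (Corollary~\ref{BM}).

\section*{Notations and conventions}

We fix a prime number $p$. A $p$-adic field is a finite extension of $\Q_p$, and $K$ always denotes such a field. We write $v$ for the valuation of an algebraic closure of $K$ such that $v(K^\times)=\Z$. We write $K^\tame$ for the maximal tamely ramified extension of $K$, whose value group is $\Z_{(p)}$. If $F/K$ is finite, then $F^\tame=FK^\tame$. We use local class field theory and local duality as in \cite{Ser79} and \cite[Chapter~I]{Mil06}. Weil restriction is denoted by $\Res_{L/K}$.

Let $V$ be a smooth quasi-projective geometrically integral $K$-variety and let $V^c$ be a smooth projective compactification of $V$. The group $\CH_0(V^c)$ is generated by the closed points of $V$ (see \cite[Complément]{CT05}), and it does not depend on the choice of $V^c$ by \cite[Proposition~6.3]{CTC79}. By resolution of indeterminacies, any morphism $f\colon V\to W$ of such varieties thus induces a homomorphism $f_*\colon\CH_0(V^c)\to\CH_0(W^c)$, which is the usual pushforward on the closed points of $V$. We set
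\[Z(V)=\CH_0(V^c)\otimes\Z_{(p)},\qquad A(V)=A_0(V^c)\otimes\Z_{(p)}.\]
If $E/K$ is a finite extension, a point $x\in V(E)$ has a class $[x]\in Z(V_E)$, and we have maps $\res_{E/K}\colon Z(V)\to Z(V_E)$ and $\Tr_{E/K}\colon Z(V_E)\to Z(V)$. For finite étale $K$-algebras, we use the same notation factor by factor. As $\Tr_{E/K}\circ\res_{E/K}$ is the multiplication by $[E:K]$, \textbf{an identity in $Z(V)$ can be checked after an extension of degree prime to $p$}.

If $G$ is a connected linear algebraic group over $K$ and $x\in G(E)$, we set
\[\varphi(x)=[x]-[1]\in A(G_E).\]
The group $A_0(G^c)$ is killed by the degree of any finite extension over which $G$ is rational. Hence $A(G)$ is its $p$-primary part $A_0(G^c)\{p\}$.

\section{\texorpdfstring{$R$}{R}-equivalence on linear algebraic groups}

In this section, we collect the known facts on $R$-equivalence that we will need. We write $x\sim y$ when two rational points of a variety are $R$-equivalent, that is, linked by a chain of rational maps from $\PP^1$. In that case $[x]=[y]$. If $T$ is a torus split by $F/K$, then $\Res_{F/K}T_F$ is open in an affine space, so that
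\begin{equation}\label{normtrivial}
x\cdot\Nm_{F/K}(t)\sim x\qquad\text{for all }x\in T(K),\ t\in T(F).
\end{equation}
In particular, the group $T(K)/R$ is killed by $[F:K]$.

The following theorem is due to Colliot-Thélène and Sansuc \cite{CTS77} for tori. For general groups it relies on \cite{Gil97,BK04}, and we use the formulation of \cite[Sections~3, 8 and~9]{CT08}.

\begin{theorem}\label{flasque}
Let $G$ be a connected reductive group over $K$. There is a central extension
\[1\to S\to H\to G\to 1\]
where $S$ is a flasque torus and $H$ is an extension of a quasi-trivial torus by a simply connected semisimple group. For any finite extension $E/K$, the connecting map induces an isomorphism of finite groups
\[\delta\colon G(E)/R\xrightarrow{\sim}\HH^1(E,S).\]
If $G$ is a torus, we can choose $S$ to be split by the splitting field of $G$.
\end{theorem}

\begin{rem}\label{deltanorm}
If $T$ is a subtorus of $G$, its inverse image in $H$ is a torus. Hence $\delta(\Nm_{E/K}x)=\cores_{E/K}\delta(x)$ for all $x\in T(E)$.
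\end{rem}

\begin{lemma}\label{rho}
There is a homomorphism $\rho\colon\CH_0(G^c)\to\HH^1(K,S)$ such that
\[\rho(\Tr_{E/K}[x])=\cores_{E/K}\delta(x)\]
for any finite extension $E/K$ and any $x\in G(E)$.
\end{lemma}
\begin{proof}
As $S$ is flasque, the $S$-torsor $H\to G$ extends to $G^c$ by \cite[Theorem~2.2]{CTS87}. The evaluation of a torsor under a torus on the zero-cycles of a proper variety factors through rational equivalence by \cite[Proposition~12]{CTS77}.
\end{proof}

\begin{lemma}\label{cores}
Let $F/K$ be a finite Galois extension, let $E/K$ be a finite extension which is linearly disjoint from $F$, and let $T$ be a $K$-torus split by $F$. Then the maps
\[\cores_{E/K}\colon\HH^1(E,T)\to\HH^1(K,T)\qquad\text{and}\qquad\Nm_{E/K}\colon T(E)/R\to T(K)/R\]
are bijective.
\end{lemma}
\begin{proof}
Let $\widehat{T}$ be the character lattice of $T$. By local duality, the first map is dual to the restriction $\HH^1(K,\widehat{T})\to\HH^1(E,\widehat{T})$. Both of these groups are equal to $\HH^1(\Gal(F/K),\widehat{T})$. For the second map, apply this to the torus $S$ of a flasque resolution of $T$ and use Remark~\ref{deltanorm}.
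\end{proof}

\section{A Brauer class on a Kummer curve}

We now construct the curves from which all of our rational equivalences will come.

\begin{definition}\label{admissible}
A triple $(K,F,a)$ is \emph{admissible} if:
\begin{enumerate}
\item $K$ is a $p$-adic field which contains a primitive $p$-th root of unity $\zeta$.
\item $F/K$ is a Galois extension whose degree $n$ is a power of $p$.
\item $a\in K^\times$, the integer $v(a)$ is prime to $p$, and $a$ is not a $p$-th power in $F^\tame$.
\end{enumerate}
\end{definition}

Throughout this section, we fix an admissible triple and we let $M=K(a^{1/p})$. This is a cyclic extension of degree $p$ of $K$ which is linearly disjoint from $F$. Let $\lambda=\zeta-1$. After multiplying $a$ by a $p$-th power, we may and will assume that the integer
\[d=v(a)-pv(\lambda),\]
which is prime to $p$, is positive. Recall that $v(\zeta^i-\zeta^j)=v(\lambda)$ if $\zeta^i\neq\zeta^j$. Recall also that $1+z$ is a $p$-th power in $K(z)$ as soon as $v(z)>pv(\lambda)$.

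\begin{constr}\label{curve}
Let $N$ be a power of $p$ which is divisible by $n$. Let $C$ be the smooth projective model of the smooth affine curve
\[y^p=w^p+a,\qquad\text{where } w=s^N.\]
It is geometrically connected since the polynomial $s^{pN}+a$ has simple roots. The morphism $s\colon C\to\PP^1$ has degree $p$. Its fiber at $0$ is a point $Q=\Spec(M)$. As $(y/w)^p=1+as^{-pN}$, its fiber at $\infty$ consists of $p$ rational points $P_0,\ldots,P_{p-1}$, where $y/w$ takes the value $\zeta^j$ at $P_j$.

For $0\leqslant i<p$, let $b_i=(y-\zeta^iw)/\lambda$. Then
\begin{equation}\label{product}
b_0b_1\cdots b_{p-1}=a/\lambda^p.
\end{equation}
Let $\theta\in\HH^1(K,\Z/n\Z)$ be the unramified character such that the cyclic algebra $(\theta,\beta)$ has invariant $v(\beta)/n$ for all $\beta\in K^\times$. If $E/K$ is finite and $\beta\in E^\times$, then by the projection formula, $(\theta,\beta)\in\Br(E)$ has invariant
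\begin{equation}\label{invariant}
[E:K]\,v(\beta)/n\in\Q/\Z.
\end{equation}
We let $u=(\theta,b_0)\in\Br(K(C))$.
\end{constr}

\begin{theorem}\label{curvetotorus}
Assume that $N$ is large enough. Let $T$ be a $K$-torus split by $F$ and let $x\in T(K)$. Then there is a morphism $g\colon C\to T^c$ which sends $Q,P_0,\ldots,P_{p-1}$ into $T$ and such that
\[g(P_0)\sim x\qquad\text{and}\qquad g(P_j)\sim 1\quad\text{for }j\neq 0.\]
\end{theorem}
\begin{proof}
Let $\Gamma=\Gal(F/K)$ and let $\Lambda$ be the cocharacter lattice of $T$. Let $B$ be the semi-local ring of $C$ at $Q,P_0,\ldots,P_{p-1}$ and let $B_F=B\otimes_KF$. As $\mathrm{Pic}(B_F)=0$, the Hochschild--Serre spectral sequence identifies $\HH^2(\Gamma,B_F^\times)$ with the kernel of $\Br(B)\to\Br(B_F)$. By Proposition~\ref{split} below, the class $u$ belongs to this group, its value at $P_j$ is zero for $j\neq 0$, and its value at $P_0$ has invariant $d/n$.

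As $d$ is prime to $n$, the class $u(P_0)$ generates $\HH^2(\Gamma,F^\times)$. By the theorem of Tate and Nakayama \cite[Chapter~IX, \S8]{Ser79}, cup product with this class is an isomorphism of Tate cohomology groups
\[\widehat{\HH}^{-2}(\Gamma,\Lambda)\xrightarrow{\sim}\widehat{\HH}^{0}(\Gamma,\Lambda\otimes F^\times)=T(K)/\Nm_{F/K}T(F).\]
Let $\xi$ be the element which is sent to the class of $x$, and let $g\in T(B)$ represent
\[\xi\cup u\in\widehat{\HH}^{0}(\Gamma,\Lambda\otimes B_F^\times)=T(B)/\Nm_{F/K}T(B_F).\]
As $T^c$ is proper, $g$ extends to a morphism $C\to T^c$. Cup products commute with evaluation at $P_j$. Hence, modulo $\Nm_{F/K}T(F)$, we have $g(P_0)=x$ and $g(P_j)=1$ for $j\neq 0$. We conclude by \eqref{normtrivial}.
\end{proof}

\begin{corollary}\label{goingup}
The point $x'=g(Q)\in T(M)$ satisfies $\Tr_{M/K}[x']=[x]+(p-1)[1]$ in $\CH_0(T^c)$. In particular,
\[\varphi(x)=\Tr_{M/K}\varphi(x')\qquad\text{and}\qquad\Nm_{M/K}x'\sim x.\]
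\end{corollary}
\begin{proof}
The first identity is obtained by pushing forward the divisor $Q-\sum_jP_j$ of $s$ along $g$. The last assertion follows from it by Lemma~\ref{rho} and Remark~\ref{deltanorm}.
\end{proof}

\begin{proposition}\label{split}
The class $u$ belongs to $\Br(C)$. Its value at $P_0$ has invariant $d/n$, and its value at $P_j$ is zero for $j\neq 0$. If $N$ is large enough, its image in $\Br(C_F)$ vanishes.
\end{proposition}
\begin{proof}
By \eqref{product}, the function $b_0$ is a unit on the affine part of $C$. As $w$ is an $n$-th power, we have
\[u=(\theta,b_0/w)=(\theta,b_0w^{p-1}).\]
For $i\neq j$, the function $b_i/w$ takes at $P_j$ the value $(\zeta^j-\zeta^i)/\lambda$, which has valuation $0$. Taking $i=0$, we see that $u$ is unramified at $P_j$ with value zero if $j\neq0$. Taking $j=0$ and using \eqref{product}, we see that $b_0w^{p-1}$ is a unit at $P_0$ whose value has valuation $d$. This proves the first two assertions.

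By \cite{Lic69}, a Brauer class on a smooth projective geometrically connected curve over a $p$-adic field is zero if it vanishes at every closed point. The class $u$ vanishes at the points at infinity of $C_F$ because $[F:K]=n$. Consider now a closed point of the affine part of $C_F$, with residue field $E$. We still write $s,w,y,b_i\in E$ for the values of these functions at this point. By \eqref{invariant}, we have to show that
\[[E:K]\,v(b_0)\in n\Z.\]
We know that $\sum_iv(b_i)=d$ and that $v(b_i-b_j)=v(w)$ for $i\neq j$.

Assume first that $v(w)\leqslant d/p$. If one of the $b_i$ had valuation less than $v(w)$, then all of them would have this same valuation, and we would get $d<pv(w)$. Hence they all have valuation at least $v(w)$, and the inequality is strict for at most one of them. Therefore $v(b_0)$ is equal to $v(w)$ or to $d-(p-1)v(w)$. Now $[E:K]\,v(w)=N\,v(\Nm_{E/K}s)$ is divisible by $n$, and so is $[E:K]\,d$. This settles the first case.

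Assume now that $v(w)>d/p$, which includes the case $w=0$. One of the $b_i$ has valuation at most $d/p$. Hence they all have the same valuation, namely $d/p$, and
\[[E:K]\,v(b_0)=nd\,[E:F]/p.\]
It thus suffices to prove that $p$ divides $[E:F]$. If this is not so, then $E$ embeds into $F^\tame$ over $F$. As $w^p+a=y^p$, this contradicts Lemma~\ref{notpower} below.
\end{proof}

\begin{lemma}\label{notpower}
If $N$ is a large enough power of $p$, then for any $s\in F^\tame$ such that $w=s^N$ satisfies $v(w)>d/p$, the element $w^p+a$ is not a $p$-th power in $F^\tame$.
\end{lemma}
\begin{proof}
The case $s=0$ is part of Definition~\ref{admissible}, so we assume that $s\neq 0$. The idea is that $w$ is very close to an element of $K^\tame$.

Let $\Delta=\Gal(F^\tame/K^\tame)$. Its order $m$ divides $n$. By Lemma~\ref{wild} below, there is a constant $c>0$ which does not depend on $s$ and such that
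\[s_0:=\prod_{\sigma\in\Delta}\sigma(s)=s^m(1+\varepsilon)\qquad\text{with }v(\varepsilon)\geqslant c.\]
Let $w_0=s_0^{N/m}\in K^\tame$, so that $w_0/w=(1+\varepsilon)^{N/m}$ and
\begin{equation}\label{divisible}
v(w)=v(w_0)\in(N/m)\,\Z_{(p)}.
\end{equation}
We have $v((1+z)^p-1)\geqslant\min(pv(z),v(p)+v(z))$ whenever $v(z)>0$. Hence, for $N$ larger than a bound which does not depend on $s$, we have $v(w_0/w-1)>pv(\lambda)$.

As $v(a)$ is prime to $p$, \eqref{divisible} shows that $v(w^p)\neq v(a)$, whence $v(w^p+a)\leqslant v(w^p)$. Therefore
\[v\left(\frac{w_0^p+a}{w^p+a}-1\right)\geqslant v\left(\frac{w_0^p}{w^p}-1\right)>pv(\lambda),\]
and $(w_0^p+a)/(w^p+a)$ is a $p$-th power in $F^\tame$.

If $w^p+a$ is a $p$-th power in $F^\tame$, then so is $w_0^p+a$, and $v(w_0)$ belongs to the set $\Sigma$ of Lemma~\ref{finitelevels} below. This is a finite set of positive rational numbers which does not depend on $N$. For $N$ large enough it does not meet $(N/m)\,\Z_{(p)}$, which contradicts \eqref{divisible}.
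\end{proof}

\begin{lemma}\label{wild}
Let $\varpi$ be a uniformizer of $F$. Then $v(\sigma(s)/s-1)\geqslant v(\varpi)$ for all $\sigma\in\Delta=\Gal(F^\tame/K^\tame)$ and all non-zero $s\in F^\tame$.
\end{lemma}
\begin{proof}
The group $\Delta$ acts trivially on the residue field. Hence, for any non-zero $t\in F^\tame$, sending $\sigma$ to the residue of $\sigma(t)/t$ defines a homomorphism $\Delta\to\overline{\mathbb{F}}_p^\times$. It is trivial because $\Delta$ is a $p$-group. In other words, $\sigma(t)/t$ is a principal unit. As $\sigma(\varpi)/\varpi$ belongs to $F$, we get $v(\sigma(\varpi)/\varpi-1)\geqslant v(\varpi)$.

The element $s$ belongs to $F'(\varpi_j)$ for some finite unramified extension $F'/F$ and some $j$-th root $\varpi_j$ of $\varpi$ with $j$ prime to $p$. The principal unit $\sigma(\varpi_j)/\varpi_j$ is a $j$-th root of $\sigma(\varpi)/\varpi$, so that $v(\sigma(\varpi_j)/\varpi_j-1)\geqslant v(\varpi)$. Now expand $s$ as a Laurent series in $\varpi_j$ with Teichmüller coefficients. These coefficients belong to $K^\tame$ and are thus fixed by $\sigma$. Hence $v(\sigma(s)-s)\geqslant v(s)+v(\varpi)$.
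\end{proof}

\begin{lemma}\label{finitelevels}
Let $\Sigma$ be the set of valuations of the non-zero elements $w\in K^\tame$ such that $v(w)>d/p$ and such that $w^p+a$ is a $p$-th power in $F^\tame$. Then $\Sigma$ is finite.
\end{lemma}
\begin{proof}
Let $I$ be the set of those $r\in\Z_{(p)}\setminus p\Z_{(p)}$ such that $0<r<pv(\lambda)$. We claim that if $z,z'\in K^\tame$ have distinct valuations in $I$, then $1+z$ and $1+z'$ have distinct classes in $K^{\tame\times}/p$. Indeed, their quotient is of the form $1+z''$ with $v(z'')\in I$. Assume that $1+z''=t^p$ with $t\in K^\tame$, so that $z''=\prod_i(t-\zeta^i)$. One of these factors has valuation less than $v(\lambda)$, so that they all have the same valuation. Then $v(z'')\in p\Z_{(p)}$, which is absurd.

Let now $w$ be as in the statement and let $r=pv(w)-v(a)$. Then $r\in\Z_{(p)}\setminus p\Z_{(p)}$ and $r>-pv(\lambda)$. The class of $w^p+a$ belongs to the kernel of
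\[K^{\tame\times}/p\to F^{\tame\times}/p,\]
which is finite by Kummer theory. If $r>pv(\lambda)$, this class is that of $a$, which is excluded by Definition~\ref{admissible}. Hence there are two cases left. Either $-r\in I$ and the class is that of $1+a/w^p$, or $r\in I$ and the class is that of $a(1+w^p/a)$. In each case, the class determines $r$ by the claim. Hence there are finitely many possible values of $r$.
\end{proof}

\section{The norm principle for tori}

Corollary~\ref{goingup} applies to very particular extensions. In this section, we show that it is nevertheless enough to control all closed points of a torus. If $T$ is a $K$-torus, $E$ is a finite étale $K$-algebra and $x\in T(E)$, we set
\[D_{E/K}(x)=\Tr_{E/K}\varphi(x)-\varphi(\Nm_{E/K}x)\in A(T).\]
This element only depends on the $R$-equivalence class of $x$, and its formation commutes with extensions of $K$.

\begin{theorem}\label{normtori}
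Let $T$ be a torus over a $p$-adic field $K$. Then $D_{E/K}(x)=0$ for any finite étale $K$-algebra $E$ and any $x\in T(E)$.
\end{theorem}
\begin{proof}
Choose a finite Galois extension of $K$ which splits $E$. We can replace $K$ with the fixed field of a Sylow $p$-subgroup of its Galois group. Then $E$ is a product of fields, each of which is obtained from $K$ by a tower of cyclic extensions of degree $p$. The result follows from Lemmas~\ref{additive} and~\ref{cyclic} below.
\end{proof}

\begin{lemma}\label{additive}
For all $x,y\in T(K)$, we have $\varphi(xy)=\varphi(x)+\varphi(y)$.
\end{lemma}
\begin{proof}
The exterior product of cycles and the multiplication of $T$ define a product $*$ on $Z(T)$, and
\[\varphi(xy)-\varphi(x)-\varphi(y)=\varphi(x)*\varphi(y).\]
We prove that this vanishes, for all $p$-adic fields at once, by induction on the $p$-part of the order of $y$ in $T(K)/R$. This number does not increase when we extend $K$.

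Let $F$ be the splitting field of $T$. By Lemma~\ref{supply} below, we can assume that there is an admissible triple $(K,F,a)$. In particular, $T(K)/R$ is a $p$-group. If $y\sim 1$, there is nothing to prove. Otherwise, let $M=K(a^{1/p})$ and let $x'\in T(M)$ be as in Corollary~\ref{goingup}. The projection formula gives
\[\varphi(x)*\varphi(y)=\Tr_{M/K}\big(\varphi(x')*\varphi(y_M)\big).\]
As $\Nm_{M/K}(y_M)=y^p$, Lemma~\ref{cores} shows that the order of $y_M$ in $T(M)/R$ is smaller than that of $y$. Hence the right hand side vanishes by induction.
\end{proof}

\begin{lemma}\label{cyclic}
Let $L/K$ be a cyclic extension of degree $p$ and let $x\in T(L)$. Then $D_{L/K}(x)=0$.
\end{lemma}
\begin{proof}
Let $F$ be the splitting field of $T_L$. Let $\nu$ be the $p$-part of $[F:L]$ and let $o$ be the $p$-part of the order of $x$ in $T(L)/R$. We argue, for all $K$ and $L$ at once, by induction on the pair $(\nu,o)$ for the lexicographic order. Neither number increases under an extension of $K$ of degree prime to $p$.

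Let $\sigma$ generate $\Gal(L/K)$. By Lemma~\ref{supply} below, we can assume that there is an admissible triple $(L,F,a)$ such that $a$ and $\sigma(a)$ are linearly independent in $L^\times/p$. In particular, $T(L)/R$ is a $p$-group. We can also assume that $x\not\sim1$.

We first extend $D_{L/K}$ to cycles. Let $T'=\Res_{L/K}T_L$, which we compactify by $\Res_{L/K}(T^c_L)$. Let $q\colon T'_L\to T_L$ be the canonical projection and let $\Nm\colon T'\to T$ be the norm. Define $\Theta\colon Z(T')\to Z(T)$ by
\[\Theta(z)=\Tr_{L/K}\,q_*\res_{L/K}(z)-\Nm_*(z)-(p-1)\deg(z)[1].\]
If $E/K$ is a finite extension and $y\in T'(E)=T(L\otimes_KE)$, then
\begin{equation}\label{Theta}
\Theta(\Tr_{E/K}[y])=\Tr_{E/K}D_{L\otimes_KE/E}(y).
\end{equation}
By Lemma~\ref{additive}, this vanishes if $E$ contains $L$, since $L\otimes_KE$ is then a split $E$-algebra.

We now apply Theorem~\ref{curvetotorus} over $L$. We get a curve $C$ over $L$, maps $s\colon C\to\PP^1_L$ and $g\colon C\to T^c_L$, and a point $x'=g(Q)\in T(M)$, where $M=L(a^{1/p})$. The morphism
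\[\Res_{L/K}(s)\colon\Res_{L/K}C\to\Res_{L/K}\PP^1_L\]
is finite and flat, because over $L$ it becomes the product of the conjugates of $s$. The rational points $0$ and $\infty$ of its target are rationally equivalent, as they lie on the diagonal $\PP^1_K$. Hence its fibers
\[\Phi_0=\Res_{L/K}\Spec(M)\qquad\text{and}\qquad\Phi_\infty=\Res_{L/K}(P_0\sqcup\cdots\sqcup P_{p-1})\]
are rationally equivalent zero-cycles on $\Res_{L/K}C$. They are finite étale $K$-schemes which $\Res_{L/K}(g)$ sends into $T'$. We push them forward along $\Res_{L/K}(g)$ and we apply $\Theta$.

The geometric points of $\Phi_\infty$ are the maps $\Gal(L/K)\to\{P_0,\ldots,P_{p-1}\}$. The constant maps give $p$ rational points, and all the other closed points have residue field $L$. By \eqref{Theta}, the contribution of $\Phi_\infty$ is therefore
\[\sum_jD_{L/K}(g(P_j))=D_{L/K}(x).\]

A closed point of $\Phi_0$ with residue field $E$ comes with a morphism of $L$-algebras $M\to L\otimes_KE$. Let $E_1,\ldots,E_h$ be the residue fields of those closed points for which $L_i=L\otimes_KE_i$ is a field, and let $x_i\in T(L_i)$ be the image of $x'$. The other closed points contribute zero, so that
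\[D_{L/K}(x)=\sum_{i=1}^h\Tr_{E_i/K}D_{L_i/E_i}(x_i).\]

It remains to see that the induction hypothesis applies to each term. If $L_i$ is not linearly disjoint from $F$ over $L$, then $[FL_i:L_i]<[F:L]$ and $\nu$ decreases. Assume that it is linearly disjoint from $F$, so that $\nu$ is unchanged. The field $L_i$ contains a $p$-th root of $a$. It also contains a $p$-th root of $\sigma(a)$, because $\sigma\otimes1$ is an automorphism of $L_i$. By the choice of $a$, the degree $[L_i:L]$ is divisible by $p^2$, so that $[L_i:M]$ is divisible by $p$. By Corollary~\ref{goingup}, we have
\[\Nm_{L_i/L}(x_i)\sim x^{[L_i:M]}.\]
Lemma~\ref{cores} then shows that the order of $x_i$ in $T(L_i)/R$ is smaller than $o$.
\end{proof}

\begin{lemma}\label{supply}
Let $T$ be a $K$-torus and let $L/K$ be a cyclic extension of degree $1$ or $p$, whose Galois group is generated by $\sigma$. There is an extension $K_1/K$ of degree prime to $p$ with the following property. If $L_1=LK_1$ and if $F_1$ is the splitting field of $T_{L_1}$, there is an element $a$ such that $(L_1,F_1,a)$ is admissible. If $[L:K]=p$, we can furthermore require $a$ and $\sigma(a)$ to be linearly independent in $L_1^\times/p$.
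\end{lemma}
\begin{proof}
Let $\Omega/K$ be a finite Galois extension which contains $L$ and $\zeta$ and which splits $T$. Let $K_0$ be the fixed field of a Sylow $p$-subgroup of $\Gal(\Omega/K)$ and let $n_0=[\Omega:K_0]$. Then $\zeta\in K_0$, because $[K_0(\zeta):K_0]$ divides both $n_0$ and $p-1$. Let $K_1/K_0$ be an unramified extension of degree prime to $p$ and let $r=[K_1:\Q_p]$. The degree $[F_1:L_1]$ divides $n_0$.

The group $L_1^\times/p$ has order $p^{[L:K]r+2}$, and at least half of its elements have valuation prime to $p$. By Kummer theory, the kernel of $L_1^\times/p\to F_1^\times/p$ has order at most $n_0$. The kernel of $F_1^\times/p\to F_1^{\tame\times}/p$ has order $p$, because a tame extension of degree $p$ is unramified. Hence at most $pn_0$ classes become trivial in $F_1^\tame$.

If $[L:K]=p$, the exact sequence
\[\HH^1(K_1,\mu_p)\to\HH^1(L_1,\mu_p)^\sigma\to\HH^2(\Z/p\Z,\mu_p)\]
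shows that at most $p^{r+3}$ classes are fixed by $\sigma$.

For $r$ large enough, we can thus find an element $a$ such that $(L_1,F_1,a)$ is admissible and whose class is not fixed by $\sigma$ if $[L:K]=p$. In that case, as $a$ and $\sigma(a)$ have the same valuation, which is prime to $p$, they are linearly independent in $L_1^\times/p$.
\end{proof}

\section{Zero-cycles on linear algebraic groups}

It remains to extend Theorem~\ref{normtori} to non-commutative groups. These have no norm map, and we use the corestriction of a flasque resolution in its place. Let $G$ be a connected reductive group over $K$ and fix a resolution as in Theorem~\ref{flasque}. For any finite extension $E/K$, there is a unique map
\[\psi\colon\HH^1(E,S)\to A(G_E)\]
such that $\psi(\delta(x))=\varphi(x)$ for all $x\in G(E)$.

\begin{proposition}\label{normgroups}
The maps $\psi$ are homomorphisms. For any finite extension $E/K$ and any $\alpha\in\HH^1(E,S)$, we have
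\begin{equation}\label{NP}
\Tr_{E/K}\psi(\alpha)=\psi(\cores_{E/K}\alpha).
\end{equation}
\end{proposition}
\begin{proof}
The fibers of $\delta\colon G(E)\to\HH^1(E,S)$ are the cosets of the image of $H(E)$. They are Zariski dense in $G_E$ and thus contain regular semisimple elements. Hence every class is of the form $\delta(x)$ for an $E$-point $x$ of some maximal torus of $G_E$.

Let $x_1$ and $x_2$ be points of subtori $T_1$ and $T_2$ of $G_E$. By Lemma~\ref{additive}, we have $\varphi(x_1,x_2)=\varphi(x_1,1)+\varphi(1,x_2)$ in $A(T_1\times T_2)$. Pushing forward along the product map $T_1\times T_2\to G_E$, we get $\varphi(x_1x_2)=\varphi(x_1)+\varphi(x_2)$. Hence $\psi$ is a homomorphism. In particular, if \eqref{NP} holds for all field extensions of some base field, it holds for all finite étale algebras over that field.

By Theorem~\ref{normtori} and Remark~\ref{deltanorm}, we already know the following case:
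\begin{itemize}
\item[$(*)$] \eqref{NP} holds if $\alpha\in\delta(T(E))$ for some subtorus $T$ of $G$ which is defined over $K$.
\end{itemize}

Assume first that $G$ is quasi-split. Let $T$ be a maximal torus of a Borel subgroup of $G$ and let $\widetilde{T}$ be its inverse image in $H$. The intersection of $\widetilde{T}$ with the derived group of $H$ is a quasi-trivial torus, because the simple coroots form a Galois-stable basis of its cocharacter lattice. Hence $\widetilde{T}$ is an extension of quasi-trivial tori and $\HH^1(E,\widetilde{T})=0$. The map $\delta\colon T(E)\to\HH^1(E,S)$ is therefore surjective and $(*)$ applies. It follows that the proposition holds whenever $G$ becomes quasi-split over an extension of degree prime to $p$.

In general, let $\beta=\cores_{E/K}\alpha$. Write $\alpha=\delta(x)$ and $\beta=\delta(y)$, where $x$ is an $E$-point of a subtorus $T_1$ of $G_E$ and $y$ is a $K$-point of a subtorus $T_2$ of $G$. Let $\Omega/K$ be a finite Galois extension which contains $E$ and splits $T_1$, $T_2$ and $S$. Let $M/K$ be given by Lemma~\ref{quasisplit} below. Then $E'=E\otimes_KM$ is a field which is linearly disjoint from $\Omega$ over $E$.

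By Lemma~\ref{cores}, there are points $x'\in T_1(E')$ and $y'\in T_2(M)$ such that $\Nm_{E'/E}x'\sim x$ and $\Nm_{M/K}y'\sim y$. The classes $\cores_{E'/M}\delta(x')$ and $\delta(y')$ both have corestriction $\beta$ to $K$. They are therefore equal, by Lemma~\ref{cores} applied to $S$. Hence
\[\Tr_{E/K}\psi(\alpha)=\Tr_{E'/K}\psi(\delta(x'))=\Tr_{M/K}\psi(\delta(y'))=\psi(\beta).\]
Here, the first equality is $(*)$ for $G_E$ and $T_1$, the second is the proposition for $G_M$, which we know by the choice of $M$, and the third is $(*)$ for $G$ and $T_2$.
\end{proof}

\begin{lemma}\label{quasisplit}
Let $\Omega/K$ be a finite Galois extension. There is a finite extension $M/K$ which is linearly disjoint from $\Omega$ and such that $G$ becomes quasi-split over an extension of $M$ of degree prime to $p$.
\end{lemma}
\begin{proof}
The group $G$ is the twist of a quasi-split group $G^*$ by a class in $\HH^1(K,G^*_{\mathrm{ad}})$. Let $\mu$ be the center of the simply connected cover $G^*_{\mathrm{sc}}$ of $G^*_{\mathrm{ad}}$ and let $t\in\HH^2(K,\mu)$ be the boundary of this class. As $\HH^1(-,G^*_{\mathrm{sc}})$ is trivial over $p$-adic fields by \cite{Kne65}, the group $G$ is quasi-split over any finite extension which kills $t$.

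We can enlarge $\Omega$ so that it trivializes the Galois action on the character group $\widehat{\mu}$. If $M$ is linearly disjoint from $\Omega$, then $\HH^0(K,\widehat{\mu})=\HH^0(M,\widehat{\mu})$. By local duality, the corestriction $\HH^2(M,\mu)\to\HH^2(K,\mu)$ is then bijective, so that $t_M$ has the same order as $[M:K]\,t$. If $[M:K]$ is divisible by a large enough power of $p$, this order is prime to $p$. In that case, choose a finite Galois extension of $M$ which kills $t_M$. The fixed field of a Sylow $p$-subgroup of its Galois group already kills $t_M$, and it has degree prime to $p$ over $M$.

We are left with finding extensions which are linearly disjoint from $\Omega$ and whose degree is divisible by an arbitrarily large power of $p$. Let $\ell>[\Omega:K]$ be a prime number and let $K_\ell/K$ be unramified of degree $\ell$. It is linearly disjoint from $\Omega$. By local class field theory, $K_\ell$ has an elementary abelian extension of degree $p^\ell$. The intersection of this extension with $\Omega K_\ell$ has degree at most $[\Omega:K]$ over $K_\ell$. Let $M$ be a complementary subextension. It is linearly disjoint from $\Omega$ over $K$, and $[M:K_\ell]$ is a power of $p$ which is at least $p^\ell/[\Omega:K]$.
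\end{proof}

\begin{theorem}\label{main}
Let $X$ be a smooth projective compactification of a connected linear algebraic group $G$ over a $p$-adic field $K$. Then $\varphi\colon G(K)/R\to A_0(X)\{p\}$ is a homomorphism which restricts to an isomorphism
\[(G(K)/R)\{p\}\xrightarrow{\sim}A_0(X)\{p\}.\]
In particular, the group $A_0(X)$ is finite.
\end{theorem}
\begin{proof}
As a variety, $G$ is the product of its maximal reductive quotient and an affine space. The projection to this quotient induces isomorphisms on $R$-equivalence classes and on $A_0$. Hence we can assume $G$ to be reductive.

The $\Z_{(p)}$-module $A(G)=A_0(X)\{p\}$ is generated by the cycles of degree zero which are supported on $G$. It is thus generated by the elements $\Tr_{E/K}\varphi(x)$ for $E/K$ finite and $x\in G(E)$. By Proposition~\ref{normgroups}, these belong to the image of the homomorphism $\psi\colon\HH^1(K,S)\to A(G)$. Hence
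\[\psi\otimes\Z_{(p)}\colon\HH^1(K,S)\otimes\Z_{(p)}\to A(G)\]
is surjective. It is injective because the map $\rho\otimes\Z_{(p)}$ of Lemma~\ref{rho} is a left inverse. By Theorem~\ref{flasque}, this proves the first assertion and shows that $A_0(X)\{p\}$ is finite. The prime-to-$p$ part of $A_0(X)$ is finite by \cite{CT05}.
\end{proof}

\begin{corollary}\label{BM}
Let $G$ and $X$ be as in Theorem~\ref{main}.
\begin{enumerate}
\item The Brauer--Manin pairing induces an injection $A_0(X)\{p\}\to\mathrm{Hom}(\Br(X),\Q/\Z)$.
\item If $G$ is a torus which is split by an extension of $p$-power degree, then $x\mapsto[x]-[1]$ is an isomorphism $G(K)/R\to A_0(X)$.
\end{enumerate}
\end{corollary}
\begin{proof}
For the first point, we can again assume $G$ to be reductive. Let $\tau\in\HH^1(X,S)$ be the torsor which defines $\rho$ and let $z$ be a non-zero element of $A_0(X)\{p\}$. The proof of Theorem~\ref{main} shows that $\rho(z)\neq0$. By local duality, there is a class $\gamma\in\HH^1(K,\widehat{S})$ such that $\rho(z)\cup\gamma\neq0$ in $\Br(K)$. By the projection formula, this is the value of $\tau\cup\gamma\in\Br(X)$ on $z$.

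For the second point, both groups are killed by the degree of a splitting field and are therefore $p$-primary.
\end{proof}

\end{document}
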